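\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}

\title{Deferral Beyond Trees:\\ Online Survivable Network Design with Constant Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online Steiner network problem, pairs of points of a metric space arrive one at a time, each asking for some number of edge-disjoint paths. If bought edges can never be removed, the best competitive ratio is $\Theta(\log n)$. For Steiner trees, a constant number of changes per arrival is known to remove this loss. Already for Steiner forests, the best known ratio with a constant number of changes is still $O(\log n)$. Is the power of recourse special to trees?

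We show that almost all of it extends to arbitrary connectivity requirements. If $N$ is the total requirement, our deterministic polynomial-time algorithm makes $O(N)$ edge changes in all and is $O(\log^* N)$-competitive. For every $c$, it can instead be made $c(2+\eps)$-competitive, with amortized recourse quadratic in the $c$-times iterated logarithm of $N$. The algorithm comes from a general theorem about online covering problems, which replaces recourse $R$ by $\mathrm{polylog}\,R$ at the price of one more offline solution. We prove that this general theorem is tight: it applies to a problem in which every ratio strictly between $c$ and $c+1$ takes recourse proportional to the $c$-times iterated logarithm, even with randomization.
\end{abstract}

\section{Introduction}

An instance of \emph{online Steiner network} (survivable network design with parallel edges) is a sequence of requests $(u,v,r)$. Here $u\ne v$ are points of a metric space and $r$ is a positive integer. The distances from a point to earlier points are revealed when it first appears. We must maintain a multigraph on the points seen so far that has $r$ edge-disjoint $u$--$v$ paths for every request, and we pay $d(u,v)$ for each copy of an edge $uv$. The case $r\equiv1$ is Steiner forest, and if all requests also share an endpoint we get Steiner tree. With irrevocable decisions, all three problems have competitive ratio $\Theta(\log n)$ on $n$ requests~\cite{IW91,BC97,Umb15}.

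For trees, a little freedom to undo decisions goes a long way. Megow, Skutella, Verschae and Wiese~\cite{MSVW12} obtained a constant ratio with a constant amortized number of edge changes, and Gu, Gupta and Kumar~\cite{GGK13} showed that one swap per arrival is enough. Both proofs depend on the exchange property of spanning trees, and Gu, Gupta and Kumar asked which other problems benefit from a few changes. The first step, to Steiner forest, was taken only recently. Long, Mahabadi, Sarkar and Tarnawski~\cite{LMST26} gave ratio $O((\log n)/\lambda)$ with amortized recourse $O(\lambda)$, for $1\le\lambda\le\log n$. At constant recourse this is no better than what is possible with none. For general requirements, we know of no earlier result on recourse.

\emph{Can constant recourse break the logarithmic barrier when there is no exchange property to lean on?} We show that it can, by a wide margin. The \emph{size} $N$ of a request sequence is the sum of its requirements. An algorithm has \emph{amortized recourse} $R$ if it inserts and deletes at most $RN$ edges on every sequence of size $N$. This is the natural unit, since a request with a new endpoint forces $r$ insertions. Let $\lg z=\max\{1,\log_2 z\}$, let $\lg^{(c)}$ be its $c$-fold iterate, and let $\log^*N$ be the least $c\ge 1$ with $\lg^{(c)}N=1$.

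\begin{theorem}[Steiner Network]\label{thm:sn}
Online Steiner network has deterministic polynomial-time algorithms with the following guarantees.
\begin{enumerate}
\item[(a)] Competitive ratio $O(\log^*N)$ and amortized recourse $O(1)$.
\item[(b)] For any $\eps\in(0,1]$ and integer $c\ge1$, competitive ratio $c(2+\eps)$ and amortized recourse $O_\eps\big((\lg^{(c)}N)^2\big)$.
\end{enumerate}
The ratios hold after every arrival, against the cut LP, and hence against the best network that may use Steiner points.
\end{theorem}

For Steiner forest we have $N=n$, so both ends of the trade-off in~\cite{LMST26} improve. At constant recourse the ratio falls from $O(\log n)$ to $O(\log^*n)$. At constant ratio the recourse falls from $O(\log n)$ to any fixed iterated logarithm. With $c=1$ we match, up to $\eps$, the offline factor $2$ of Jain~\cite{Jai01}.

Theorem~\ref{thm:sn} is an instance of a general result. Roughly, a problem has a \emph{$(\beta,\gamma,p)$-sieve} if an online algorithm that may set aside a $1/x$ fraction of the requests is $O(\log^p x)$-competitive, and its past purchases can be replaced at any time by a small $\beta$-approximate solution. Definition~\ref{def:sieve} makes this precise.

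\begin{theorem}[General Reduction]\label{thm:gen}
Suppose an online covering problem has a $(\beta,\gamma,p)$-sieve, and let $\eps\in(0,1]$. For every integer $c\ge1$, it has a $c(\beta+\eps)$-competitive algorithm with amortized recourse $O\big((\lg^{(c)}N)^p\big)$. It also has a $(\beta+\eps)(\log^*N+1)$-competitive algorithm with amortized recourse $O(1)$. The hidden constants depend only on $\beta,\gamma,p$ and $\eps$.
\end{theorem}

Our last result shows that neither the iterated logarithms nor the jumps at the integers can be avoided at this level of generality.

\begin{theorem}[Tight Trade-off]\label{thm:lb}
There is an online covering problem with a $(1,3,1)$-sieve for which the following holds. Let $c\ge1$ be an integer, $\eta\in(0,1]$ and $\lg^{(c)}N\ge6$. Any randomized algorithm that is $(c+1-\eta)$-competitive on inputs of size at most $N$ has amortized recourse at least $\frac{\eta}{96}\lg^{(c)}N$ on these inputs. In particular, constant recourse forces ratio $\log^*N-O(1)$.
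\end{theorem}

For this problem, then, every fixed ratio strictly between $c$ and $c+1$ takes recourse $\Theta(\lg^{(c)}N)$. Note that Theorem~\ref{thm:lb} is not a lower bound for Steiner network itself, where we leave open whether $\log^*N$ can be replaced by a constant. Also, our recourse bounds are amortized, unlike the single-swap bound of~\cite{GGK13}.

\subsection{Sieves and Checkpoints: The Main Ideas}

Consider Steiner tree first, and suppose we know that the optimum is at most $W$. Attach each new terminal to its nearest predecessor, unless that edge would be longer than about $xW/N$; in that case \emph{defer} the terminal. Deferred terminals are far from each other, so there are at most $N/x$ of them. The edges we buy cost $O(W\log x)$, because only $\log x$ length scales matter.

Now suppose we have a competitive algorithm $\cA$ with large recourse $R$. Take $x=R$ and hand the deferred requests to $\cA$. They are so few that $\cA$ makes only $N$ changes. Each time our own purchases reach $\eps W$, we discard everything and install a fresh offline solution, a \emph{checkpoint}. This happens $O(\log R)$ times. So the recourse has dropped from $R$ to $O(\log R)$, while the ratio has grown by an additive constant. Repeating this $\log^*N$ times makes the recourse constant.

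Beyond trees, the difficulty is the checkpoint. The $O(\log n)$-competitive algorithms for forests and networks buy edges between nearby terminals of \emph{different} requests, and they depend on these edges later. We call such edges \emph{links}. An offline solution has no reason to connect the ends of a link, so installing one destroys the invariants of the online algorithm. We cannot simply keep the links, since they may cost $\Theta(W\log x)$.

We therefore make each link much shorter than the requests it joins, and we require the checkpoint to connect the ends of every link. The main technical step shows that this barely raises the LP value, for all requirement values at once. In any fractional solution, long requests that are poorly connected to one another must route their flows through disjoint regions, which we find with a Gomory--Hu tree. Each region contains a long flow, and this flow pays for a short link. So almost all links are implied by the original requests, and the others are cheap.

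\subsubsection{The Algorithm in Brief}

The algorithm has $c$ layers. Each layer holds a checkpoint and the edges it has bought since that checkpoint. When a request reaches a layer, the layer
\begin{enumerate}
\item[(i)] links the endpoints to nearby net points, one scale at a time;
\item[(ii)] buys direct edges or passes the request to the next layer, unless the request is already implied; and
\item[(iii)] if its purchases have become too expensive, computes a new checkpoint and empties all later layers.
\end{enumerate}
The network we maintain is the sum of the layers.

\subsection{Related Work}

Recourse for Steiner tree goes back to Imase and Waxman~\cite{IW91}. After~\cite{MSVW12,GGK13}, Gupta and Kumar~\cite{GK14} allowed terminals to depart, and Maharjan, Bhattarai, Sharma and Kulkarni~\cite{MBSK26} obtained constant worst-case recourse in the fully dynamic setting. The closest work to ours is~\cite{LMST26}. It maintains the clustering of a particular offline Steiner forest algorithm and pins cheap edges, whereas we use the offline algorithm as a black box.

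Our linking procedure is a variant of the algorithm of Berman and Coulston~\cite{BC97}; see also the net-based version in~\cite{GRTU17}. Running it separately for each requirement class is due to Umboh~\cite{Umb15}. Online survivable network design without parallel edges is a different problem, which we do not treat; see~\cite{GKR12,HS26}.

Alternating between an online algorithm and periodic offline recomputation is an established idea, which Berndt et al.~\cite{BDGJK19} turned into a framework for packing problems with bounded migration. Our first layer is of this kind. Keeping several separately rebuilt structures recalls Bentley and Saxe~\cite{BS80}, and obtaining $\log^*$ by bootstrapping is familiar from range queries~\cite{AS87}. What we add is the use of deferral to feed a low-recourse algorithm into itself, the bound on the LP cost of links, and the matching lower bound.

\section{A Low-Recourse Algorithm from a Sieve}\label{sec:gen}

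An \emph{online covering problem} has \emph{items} with nonnegative costs, and \emph{requests} with positive integer sizes. Each request is \emph{served} by certain finite multisets of items, and adding items never stops a request from being served. The allowed request sequences are closed under taking subsequences. Recourse counts insertions and deletions of items. We start from the empty multiset, so it suffices to count insertions.

We compare with a \emph{benchmark} $\Lambda(Q)\le\opt(Q)$ that the algorithm can evaluate. We assume that $\Lambda(Q)>0$ for nonempty $Q$, and that $\Lambda$ does not increase when we pass to a subsequence. If running time is no concern, one can take $\Lambda=\opt$. A sequence $Q$ is \emph{$(N,W)$-bounded} if its total size is at most $N$ and $\Lambda(Q)\le W$. All logarithms are to base $2$.

\begin{definition}\label{def:sieve}
Let $\beta,\gamma,p\ge1$. A \emph{$(\beta,\gamma,p)$-sieve} is an online procedure that is given $N,W>0$ and $x\ge1$, and then reads an $(N,W)$-bounded sequence. For each request it buys a multiset of items, called a \emph{patch}, and decides whether to \emph{defer} the request. After $t$ requests it can output a multiset $C_t$, called a \emph{checkpoint}, with $C_0=\emptyset$. We require the following.
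\begin{enumerate}
\item[(S1)] Let $0\le s\le t$. Take the sum of $C_s$, the patches of requests $s+1,\dots,t$, and any multiset serving the deferred requests among $s+1,\dots,t$. This sum serves requests $1,\dots,t$.
\item[(S2)] Each checkpoint has at most $\gamma N$ items and costs at most $\beta W$.
\item[(S3)] All patches together have at most $\gamma N$ items and cost at most $\gamma\log^p(2x)\,W$.
\item[(S4)] The deferred requests have total size at most $N/x$.
\end{enumerate}
\end{definition}

We begin with a weaker form of Theorem~\ref{thm:gen}, in which $N$ and $W$ are known.

\begin{theorem}\label{thm:weak}
Suppose a $(\beta,\gamma,p)$-sieve exists, and let $\eta\in(0,1]$. There is a constant $D=D(\gamma,p,\eta)$ such that, given $c,N\ge1$ and $W>0$, we can maintain a solution of cost at most $c(\beta+\eta)W$ on any $(N,W)$-bounded sequence, with at most $D(\lg^{(c)}N)^p\,N$ insertions.
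\end{theorem}

\subsection{The Boosting Step}

Fix $N\ge 1$. Call an algorithm \emph{$(\alpha,R)$-good} if, given any $N'\le N$ and any $W$, it maintains a solution of cost at most $\alpha W$ on every $(N',W)$-bounded sequence, with at most $RN'$ insertions. Put
\[ h(x)=(\gamma+1)\Big(1+\frac{\gamma}{\eta}\log^p(2x)\Big). \]

\begin{lemma}\label{lem:boost}
There is a $(\beta+\eta,\,h(2N))$-good algorithm. If there is an $(\alpha,R)$-good algorithm $\cA$ with $R\ge1$, then there is an $(\alpha+\beta+\eta,\,h(R))$-good algorithm.
\end{lemma}

\begin{proof}
We prove the second statement first. Given $N'$ and $W$, run a single copy of the sieve over the whole sequence, with $x=R$. Let $s$ be the time of the last \emph{reset}, initially $0$. Our solution is the sum of
\begin{itemize}
\item the checkpoint $C_s$,
\item the patches bought after time $s$, and
\item the solution of a copy of $\cA$, with parameters $(N'/R,W)$, that receives the requests deferred after time $s$.
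\end{itemize}
If at time $t$ the patches bought after time $s$ cost more than $\eta W$, we reset. That is, we discard all three parts, set $s=t$, install $C_t$, and start a new copy of $\cA$. The sieve itself is not restarted.

By (S4) and the monotonicity of $\Lambda$, every copy of $\cA$ receives an $(N'/R,W)$-bounded sequence. Our solution is feasible by (S1), and it costs at most $(\beta+\eta+\alpha)W$.

Different resets are caused by disjoint sets of patches. So by (S3), the number $k$ of resets is at most $\gamma\log^p(2R)/\eta$. Checkpoints account for at most $k\gamma N'$ insertions, and patches for at most $\gamma N'$. Each of the $k+1$ copies of $\cA$ makes at most $R\cdot N'/R=N'$ insertions. The total is at most $(\gamma+1)(k+1)N'\le h(R)N'$.

For the first statement, run the same algorithm with $x=2N$. The deferred requests have total size less than $1$, so there are none and $\cA$ is not needed.
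\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let $R_1=h(2N)$ and $R_{c+1}=h(R_c)$. By Lemma~\ref{lem:boost}, there is a $(c(\beta+\eta),R_c)$-good algorithm for each $c$. We have $h(x)\le B\log^p(2x)$ for $x\ge1$, where $B=(\gamma+1)(1+\gamma/\eta)$. Choose $D\ge2$ large enough that $D\ge B(\log(2D)+p)^p$.

Write $L_c=\lg^{(c)}N\ge1$. We show by induction that $R_c\le DL_c^p$. First, $R_1\le B(3L_1)^p\le DL_1^p$. If the bound holds for $c$, then
\[ R_{c+1}\le B\big(\log(2D)+pL_{c+1}\big)^p\le B\big(\log(2D)+p\big)^pL_{c+1}^p\le DL_{c+1}^p. \qedhere\]
\end{proof}

\subsection{The Final Algorithm}

We can guess $N$ by doubling. The benchmark needs more care, since it may grow through arbitrarily many scales, and we cannot rebuild the whole solution at each one.

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Let $\eta=\eps/(5\beta)$, and let $m$ be the least integer with $(1+\eta)^m\ge(1+\eta)/\eta^2$. The \emph{phase} of a request is $\lceil\log_{1+\eta}\Lambda(Q)\rceil$, where $Q$ is the prefix ending with that request. Phases never decrease. While the current phase is $\varphi$, put $W=(1+\eta)^\varphi$. Requests of phase greater than $\varphi-m$ are \emph{active}, and the others are \emph{frozen}.

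When the requests of a phase $\psi$ become frozen, we run a sieve on them alone, with their total size and the bound $(1+\eta)^\psi$ as parameters. We keep its last checkpoint forever. This takes at most $\gamma N$ insertions over all phases. The cost of these checkpoints is at most
\[ \beta\sum_{\psi\le\varphi-m}(1+\eta)^\psi=\beta W(1+\eta)^{-m}\,\frac{1+\eta}{\eta}\le\beta\eta W. \]

We serve the active requests by Theorem~\ref{thm:weak} with parameters $(N',W)$, where $N'$ is the least power of two that is at least their total size. Whenever $\varphi$ or $N'$ changes, we discard this part of the solution and rerun the algorithm on the active requests. Since $W\le(1+\eta)\Lambda(Q)$, the competitive ratio is at most
\[ \big(c(\beta+\eta)+\beta\eta\big)(1+\eta)\le c\beta(1+2\eta)(1+\eta)\le c(\beta+\eps). \]

Within one phase the active set only grows, so the values of $N'$ used sum to at most four times its final size. Each request is active in at most $m$ phases. Hence all values of $N'$ ever used sum to at most $4mN$. Also $N'\le2N$, so $\lg^{(c)}N'\le2\lg^{(c)}N$. The number of insertions is therefore at most $\big(\gamma+4mD(2\lg^{(c)}N)^p\big)N$.

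For the second statement, use $c=\log^*N'$ in each run. Then $\lg^{(c)}N'=1$ and $c\le\log^*N+1$.
\end{proof}

If the sieve and the benchmark can be computed in polynomial time, then so can this algorithm. (There is no need to take $c$ larger than $\log^*N'$.)

\section{A Sieve for Steiner Network}\label{sec:sieve}

The items are now edges, and a request $(u,v,r)$ has size $r$. For capacities $y\ge0$ on the edges, let $y(\partial S)$ be the capacity of the cut $S$, let $\cost(y)=\sum_{uv}d(u,v)y_{uv}$, and let $\lambda_y(u,v)$ be the value of a minimum $u$--$v$ cut, with $\lambda_y(u,u)=\infty$. For every $z$, the relation $\lambda_y(u,v)\ge z$ is an equivalence relation. Our benchmark is the cut LP,
\[ \LP(Q)=\min\{\cost(y): y\ge0,\ \lambda_y(u,v)\ge r\text{ for all }(u,v,r)\in Q\}. \]
We use three classical results.

\begin{fact}[Parsimony~\cite{GB93}]\label{f:pars}
On any finite metric containing the terminals, the LP has an optimal solution in which each point has degree equal to the largest requirement of a request containing it (zero if there is none).
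\end{fact}

So Steiner points do not change $\LP(Q)$. It follows that $\LP$ is monotone and is at most $\opt$. Moreover, some optimal solution has total capacity at most the size of $Q$.

\begin{fact}[Rounding~\cite{Jai01}]\label{f:jain}
For any nonnegative edge costs, one can find in polynomial time an integral solution costing at most twice the LP optimum for those costs.
\end{fact}

\begin{fact}[Cut Trees~\cite{GH61}]\label{f:gh}
For any capacities $y$ there is a tree $T$ on the same points, with edge weights $w$, such that $\lambda_y(u,v)$ is the least weight on the $u$--$v$ path in $T$. For each $e\in T$, the two components of $T-e$ form a cut of $y$-capacity $w(e)$.
\end{fact}

Fix $\delta\in(0,1/2]$, and let $\cC=\{\lfloor(1+\delta)^i\rfloor:i\ge0\}$ be the set of \emph{classes}. Every positive integer $r$ can be rounded up to a class that is at most $(1+\delta)r$. Summing a geometric series whose terms are less than $r+1\le 2r$ gives
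\begin{equation}\label{eq:geo}
\sum_{r'\in\cC,\ r'\le r}r'\le\frac{2r(1+\delta)}{\delta}\le\frac{3r}{\delta}\qquad\text{for all }r\in\cC.
\end{equation}

\begin{theorem}\label{thm:sieve}
Steiner network with requirements in $\cC$ and benchmark $\LP$ has a deterministic polynomial-time $(2+12\delta,\gamma,2)$-sieve, where $\gamma$ depends only on $\delta$.
\end{theorem}

This is all that we need for our main result.

\begin{proof}[Proof of Theorem~\ref{thm:sn}]
Let $\delta=\eps/22$, and round each requirement up to a class. This raises the size and the LP value by a factor of at most $1+\delta$. Apply Theorem~\ref{thm:gen}, with error $\delta$, to the sieve of Theorem~\ref{thm:sieve}. Part (b) follows because $(1+\delta)(2+13\delta)\le2+\eps$. Part (a) follows from the second statement of Theorem~\ref{thm:gen}, with $\eps=1$.
\end{proof}

The rest of this section describes the sieve, and Section~\ref{sec:analysis} analyzes it.

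\subsection{The Linking Procedure}

Given $N$, $W$ and $x$, define
\[ J=\Big\lceil\log\frac{12x}{\delta}\Big\rceil,\qquad \theta=\frac{\delta^3}{3(J+1)},\qquad \rho_i=\frac{2^iW}{N}\quad(0\le i\le J). \]
The \emph{level} of a request $(u,v,r)$ is the largest $j\in\{0,\dots,J\}$ with $d(u,v)\ge\rho_j/\theta$, or $-1$ if there is no such $j$. A point is \emph{$(r,i)$-high} if it is an endpoint of a request of class $r$ and level at least $i$.

For each class $r$ we keep the following objects, all initially empty:
\begin{itemize}
\item sets of points $Z_{r,0},\dots,Z_{r,J}$, called \emph{nets};
\item a forest $F_r$, whose edges are called \emph{links}; and
\item a graph $G_r$, which consists of $F_r$ and one edge $uv$ for each processed request $(u,v,r)$.
\end{itemize}
The graphs $F_r$ and $G_r$ are only bookkeeping. They record pairs that the real network must keep $r$-edge-connected.

\begin{center}
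\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Processing a request $(u,v,r)$ of level $j$:}
\begin{enumerate}
\item For each endpoint $a\in\{u,v\}$, and for $i=0,\dots,j$ in order:
\begin{enumerate}
\item If no point of $Z_{r,i}$ is within distance $\rho_i$ of $a$, add $a$ to $Z_{r,i}$.
\item Otherwise let $z$ be such a point. If $a$ and $z$ are not connected in $F_r$, add $az$ to $F_r$ as a \emph{level-$i$ link}, and buy $r$ copies of $az$.
\end{enumerate}
\item If $u$ and $v$ are not connected in $G_r$, call the request \emph{new}. If it is new and $j<J$, buy $r$ copies of $uv$. If it is new and $j=J$, defer it.
\item Add $uv$ to $G_r$.
\end{enumerate}
\end{minipage}}
\end{center}

Two properties are immediate. The points of $Z_{r,i}$ are $(r,i)$-high and are at distance more than $\rho_i$ from each other. A level-$i$ link of $F_r$ joins two $(r,i)$-high points and has length at most $\rho_i$.

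\subsection{The Checkpoint Procedure}

Let $Q$ be the requests so far. Form $Q^+$ from $Q$ by adding a request $(a,z,r)$ for every class $r$ and every link $az\in F_r$. The checkpoint is the solution for $Q^+$ given by Fact~\ref{f:jain}, for the edge costs $d(u,v)+\delta W/N$. The added term keeps the number of edges small.

\section{Analysis}\label{sec:analysis}

Properties (S1), (S3) and (S4) follow from transitivity and a packing argument. The main work is (S2), which we prove in Sections~\ref{sec:pairs} and~\ref{sec:check}.

\begin{lemma}\label{lem:feas}
Property (S1) holds.
\end{lemma}

\begin{proof}
Let $H$ be the multigraph in (S1). We show that $\lambda_H(a,b)\ge r$ for every class $r$ and every edge $ab$ of $G_r$ at time $t$, by induction on the order in which these edges were added. Edges added by time $s$ are requests of $Q^+$, so $C_s$ takes care of them. A later link is bought with multiplicity $r$. A later new request is either bought with multiplicity $r$, or deferred and hence served by assumption. The endpoints of any other request are joined by a path of earlier edges of $G_r$, and transitivity applies.
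\end{proof}

\subsection{Disjoint Balls and the Cost of Patches}

\begin{lemma}\label{lem:net}
For each $i\in\{0,\dots,J\}$, we have $\sum_r r|Z_{r,i}|\le12W/(\delta\rho_i)$.
\end{lemma}

\begin{proof}
Scan the pairs $(r,z)$ with $z\in Z_{r,i}$ in non-increasing order of $r$. Select a pair if $z$ is at distance more than $\rho_i/2$ from all points selected before. Every pair is then within distance $\rho_i/2$ of a selected pair of at least its class. A selected point is within distance $\rho_i/2$ of at most one point of each net. If $r_z$ denotes the class of a selected point $z$, then \eqref{eq:geo} gives $\sum_r r|Z_{r,i}|\le(3/\delta)\sum_z r_z$.

Let $y$ be feasible for the requests, with $\cost(y)\le W$. For selected $z$, put $f_z(u)=\min\{d(z,u),\rho_i/4\}$. Since $z$ is $(r_z,i)$-high, every ball around $z$ of radius less than $\rho_i/4$ separates a request of class $r_z$. Integrating over the radius gives
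\[ r_z\rho_i/4\le\sum_{uv}y_{uv}\,|f_z(u)-f_z(v)|. \]
Selected points are more than $\rho_i/2$ apart, so the triangle inequality gives $\sum_z|f_z(u)-f_z(v)|\le d(u,v)$ for each edge $uv$. Hence $\sum_z r_z\le4W/\rho_i$.
\end{proof}

\begin{lemma}\label{lem:count}
For $i\ge1$, the forest $F_r$ has at most $|Z_{r,i-1}|$ links of level $i$. For $j\ge0$, there are at most $|Z_{r,j}|$ new requests of class $r$ and level $j$.
\end{lemma}

\begin{proof}
Once Step~1 has handled a point at index $i$, that point is connected in $F_r$ to a point of $Z_{r,i}$. Both ends of a level-$i$ link were handled earlier at index $i-1$. So the link merges two components of $F_r$ that each meet $Z_{r,i-1}$. The number of such components increases only when a point joins $Z_{r,i-1}$, and then by at most one. This gives the first bound. In the same way, a new request of level $j$ merges two components of $G_r$ that each meet $Z_{r,j}$.
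\end{proof}

\begin{lemma}\label{lem:patch}
Properties (S3) and (S4) hold with $p=2$, for a suitable $\gamma=\gamma(\delta)$.
\end{lemma}

\begin{proof}
Each $F_r$ is a forest on the endpoints of the class-$r$ requests. Therefore
\begin{equation}\label{eq:links}
\sum_r r|F_r|\le2N,
\end{equation}
and the patches contain at most $3N$ edges. We bound their cost using Lemmas~\ref{lem:net} and~\ref{lem:count}.
\begin{itemize}
\item Links of level $0$ cost at most $2N\rho_0=2W$.
\item Links of a level $i\ge1$ cost at most $\rho_i\sum_r r|Z_{r,i-1}|\le24W/\delta$.
\item New requests of level $-1$ cost at most $N\rho_0/\theta=W/\theta$.
\item New requests of a level $0\le j<J$ have length less than $2\rho_j/\theta$. They cost at most $(2\rho_j/\theta)\sum_r r|Z_{r,j}|\le24W/(\delta\theta)$.
\end{itemize}
The total is $O((J+1)W/(\delta\theta))=O((J+1)^2W/\delta^4)$, which is $O_\delta(\log^2(2x))\,W$. Finally, the deferred requests have total size at most $\sum_r r|Z_{r,J}|\le12N/(\delta2^J)\le N/x$.
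\end{proof}

\subsection{Poorly Connected Pairs Do Not Share}\label{sec:pairs}

Long requests can share most of their routes, so the sum of their lengths is usually no lower bound on the cost. The next lemma says that it becomes one, up to a factor $\delta$, when the requests are connected to each other slightly less well than they are connected internally.

\begin{lemma}\label{lem:key}
Let $y\ge0$ be capacities, and let $(u_a,v_a,r_a)$, for $a=1,\dots,m$, be requests with $r_1\ge\dots\ge r_m$. Suppose that
\begin{enumerate}
\item[(i)] $\lambda_y(u_a,v_a)\ge r_a$ and $d(u_a,v_a)\ge L$ for all $a$, and
\item[(ii)] $\lambda_y(u_a,u_b)<(1-\delta)r_b$ for all $a<b$.
\end{enumerate}
Then $\cost(y)\ge\delta L\sum_a r_a$.
\end{lemma}

\begin{proof}
Take a tree $T$ as in Fact~\ref{f:gh}. We delete edges $e_2,\dots,e_m$ from it one at a time. Before $e_b$ is deleted, each component will contain exactly one of $u_1,\dots,u_{b-1}$. Let $u_a$ be the one in the component of $u_b$. By (ii), $u_a\ne u_b$. Let $e_b$ be a lightest edge on the $u_a$--$u_b$ path. Deleting it preserves the invariant, and
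\begin{equation}\label{eq:eb}
w(e_b)=\lambda_y(u_a,u_b)<(1-\delta)r_b.
\end{equation}
At the end we have a partition $U_1,\dots,U_m$ of the points, with $u_a\in U_a$.

We claim that $v_k\in U_k$ for every $k$. If not, some $e_b$ lies on the $u_k$--$v_k$ path in $T$. By (i), every edge of this path has weight at least $r_k$. So $w(e_b)\ge r_k$, and \eqref{eq:eb} gives $r_b>r_k$ and hence $b<k$. Now $u_k$ reaches $e_b$ along edges of weight at least $r_k$. So does $u_b$, because $e_b$ was a lightest edge on a path ending at $u_b$. Thus $\lambda_y(u_b,u_k)\ge r_k$, contradicting (ii).

Every edge of the network that joins two different parts crosses the cut of $T-e_b$ for some $b$. Each such edge lies on the boundary of exactly two parts. By \eqref{eq:eb},
\[ \frac12\sum_a y(\partial U_a)\le\sum_{b\ge2}w(e_b)\le(1-\delta)\sum_a r_a. \]

For each $a$ separately, send $r_a$ units of flow from $u_a$ to $v_a$ within the capacities $y$, and decompose this flow into paths. A path that leaves $U_a$ uses at least two edges of $\partial U_a$. So at least $r_a-\frac12y(\partial U_a)$ units stay inside $U_a$, on paths of length at least $L$. The edges inside $U_a$ therefore contribute at least $L\big(r_a-\frac12y(\partial U_a)\big)$ to $\cost(y)$. These edge sets are disjoint, and summing over $a$ proves the lemma.
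\end{proof}

\subsection{Bounding the Cost of a Checkpoint}\label{sec:check}

\begin{lemma}\label{lem:inflate}
At all times, $\LP(Q^+)\le(1+3\delta)W$.
\end{lemma}

\begin{proof}
Let $y$ be feasible for $Q$, with $\cost(y)\le W$. For a class $r$, call two points \emph{$r$-equivalent} if $\lambda_y(u,v)\ge(1-\delta)r$. Fix $i\in\{0,\dots,J\}$, and let $m_r$ be the number of $r$-equivalence classes that contain an $(r,i)$-high point. We first bound $\sum_r rm_r$.

Scan the pairs $(r,u)$ with $u$ an $(r,i)$-high point, in non-increasing order of $r$. Select a pair if $u$ is not $r$-equivalent to any point selected before. Let $(r_1,u_1),(r_2,u_2),\dots$ be the selected pairs. Let $v_a$ be the other endpoint of a request that makes $u_a$ an $(r_a,i)$-high point. These requests satisfy the hypotheses of Lemma~\ref{lem:key} with $L=\rho_i/\theta$, so $\sum_a r_a\le\theta W/(\delta\rho_i)$. Each of the $m_r$ equivalence classes contains some $u_a$ with $r_a\ge r$. Hence $m_r\le|\{a:r_a\ge r\}|$, and \eqref{eq:geo} gives
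\begin{equation}\label{eq:mr}
\sum_r rm_r\le\frac3\delta\sum_a r_a\le\frac{3\theta W}{\delta^2\rho_i}.
\end{equation}

We now build a solution for $Q^+$, starting from $y/(1-\delta)$. In this vector, $r$-equivalent points have connectivity at least $r$. For each $r$ and $i$, contract the $r$-equivalence classes and choose a spanning forest of the level-$i$ links of $F_r$ in the contracted graph. Add capacity $r$ to each chosen link. By transitivity, the ends of every level-$i$ link of $F_r$ now have connectivity at least $r$.

The ends of these links are $(r,i)$-high, so the chosen forest has at most $m_r$ links, each of length at most $\rho_i$. By \eqref{eq:mr}, one index $i$ adds cost at most $3\theta W/\delta^2$ over all classes. By the choice of $\theta$, all $J+1$ indices add at most $\delta W$. The total cost is at most $W/(1-\delta)+\delta W\le(1+3\delta)W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
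In view of Lemmas~\ref{lem:feas} and~\ref{lem:patch}, only (S2) remains. By \eqref{eq:links}, $Q^+$ has size at most $3N$. So by Fact~\ref{f:pars} and Lemma~\ref{lem:inflate}, it has a fractional solution of cost at most $(1+3\delta)W$ and total capacity at most $3N$. Under the costs $d(u,v)+\delta W/N$, this solution costs at most $(1+6\delta)W$.

By Fact~\ref{f:jain}, the checkpoint has modified cost at most $(2+12\delta)W$. This bounds its true cost. Each of its edges has modified cost at least $\delta W/N$, so it has at most $8N/\delta$ edges. All steps of the sieve run in polynomial time.
\end{proof}

\section{A Tight Lower Bound}\label{sec:lb}

To prove Theorem~\ref{thm:lb}, we use a network design problem on a line in which each request accepts only certain kinds of cable.

\subsection{Colored Intervals}

An item is a half-open interval $I'\subseteq[0,1)$ together with a color, and it costs $|I'|$. A request $(I,A)$ has size $1$, and consists of a dyadic interval $I\subseteq[0,1)$ and a finite set $A$ of colors. It is served if $I$ is covered by items that are contained in $I$ and have colors in $A$. A sequence is allowed if no interval is requested twice and all its color sets have a common element. The benchmark is $\opt$.

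\begin{lemma}\label{lem:col}
The optimum equals the length of the union of the requested intervals, and the problem has a $(1,3,1)$-sieve.
\end{lemma}

\begin{proof}
Cut the union at all endpoints of requested intervals, and give each piece a common color. This serves every request with at most $2N$ items, and no solution is cheaper. We use it as the checkpoint.

Defer a request $(I,A)$ if $|I|\ge2xW/N$. Otherwise buy $I$ with any color in $A$. Properties (S1) and (S2) are clear. Requested intervals of one length $\ell$ are disjoint, so there are at most $W/\ell$ of them. Summing over the powers of two $\ell\ge2xW/N$ gives (S4). Patches of length at most $W/N$ cost at most $W$ in all. At most $1+\log(2x)$ other lengths are bought, and each costs at most $W$. Since $2+\log(2x)\le3\log(2x)$, this gives (S3).
\end{proof}

\subsection{The Adversary}

The adversary asks for all of $[0,1)$ again and again, each time at a different resolution and with fewer colors. A cover made of short items can be reused for long intervals, but only after it has been bought again in a surviving color. That takes many insertions, and long intervals bring too few requests to pay for them.

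\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Suppose a randomized algorithm makes at most $RN'$ insertions in expectation on every input of size $N'\le N$. Let $K=\lfloor\frac16\lg^{(c)}N\rfloor$, so that $K\ge\frac1{12}\lg^{(c)}N$. We build an input, independent of the algorithm's random choices, on which its expected cost at some moment is at least $(c+1-8R/K)\,\opt$. Ratio $c+1-\eta$ then implies $R\ge\eta K/8\ge\frac{\eta}{96}\lg^{(c)}N$.

\medskip\noindent\textbf{The tree.}
Set $n_0=1$ and $J_0=0$. For $0\le a<c$, set
\[ n_{a+1}=K\,2^{a+J_a},\qquad J_{a+1}=J_a+n_{a+1}. \]
Each $n_a$ divides $n_{a+1}$. Take a rooted tree of depth $c$ with $n_a$ nodes at depth $a$, in which nodes of equal depth have equally many children. Number its $M=J_c+1$ nodes $0,\dots,J_c$ in breadth-first order, so that nodes of depth $a$ have numbers at most $J_a$. If node $v$ has number $i$, let $\ell(v)=2^{i-J_c}$.

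\medskip\noindent\textbf{The input.}
Visit the nodes in depth-first preorder. At node $v$, issue a \emph{batch} that requests all dyadic intervals of length $\ell(v)$, each with a color set $A(v)$ defined below. The input has size $N_0<2^{J_c+1}$.

We check that $N_0\le N$. For $a\ge1$ we have $J_a\ge\max\{a,K\}$, so $J_{a+1}\le J_a(1+4^{J_a})\le8^{J_a}$. Hence $6J_{a+1}\le2^{6J_a}$. Also $N_0\le2^{6J_c}$. So $N_0$ is at most the result of applying $z\mapsto2^z$ a total of $c$ times to $6J_1=6K\le\lg^{(c)}N$, which is at most $N$.

Start with $M^M$ colors. Before the batch of $v$, split the current color set into $M$ equal parts. The expected number of insertions so far is at most $RN_0$. So for some part, the expected number of earlier insertions with a color in that part is at most $RN_0/M$. This part becomes $A(v)$, and it is the new current set. The sets are nested and nonempty, so the input is allowed. From the end of the first batch on, $\opt=1$.

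\medskip\noindent\textbf{Counting insertions.}
Let $X_v$ be the number of insertions of items with a color in $A(v)$, up to the end of the last batch in the subtree of $v$. Each of these occurs either before the batch of $v$ or during the batches of its subtree. Subtrees rooted at the same depth occupy disjoint periods of time. So for each depth $a$,
\begin{equation}\label{eq:X}
\sum_{v\text{ of depth }a}\mathbb E[X_v]\le M\cdot\frac{RN_0}{M}+RN_0\le4R\,2^{J_c}.
\end{equation}

\medskip\noindent\textbf{The cost at a leaf.}
Consider the solution just after the batch of a leaf $v_c$, and let $v_0,\dots,v_c$ be the path from the root to that leaf. Fix a point $z\in[0,1)$. For each $a$, the solution has an item $e_a$ that contains $z$, has length at most $\ell(v_a)$, and has a color in $A(v_a)$.

Suppose $e_a=e_b$ for some $b>a$. Then $e_a$ has length at most $\ell(v_a)$ and a color in $A(v_b)\subseteq A(v_{a+1})$. Items with these two properties cover a set of measure at most $\ell(v_a)X_{v_{a+1}}$. The number of distinct items among $e_0,\dots,e_c$ is $c+1$ minus the number of indices $a$ for which such a $b$ exists. Integrating over $z$, the solution costs at least
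\[ c+1-\sum_{a=0}^{c-1}\ell(v_a)X_{v_{a+1}}. \]

Now average over the leaves. For a uniformly random leaf, $v_{a+1}$ is uniform among the nodes of its depth, and $\ell(v_a)\le2^{J_a-J_c}$. By \eqref{eq:X}, the expectation of the $a$-th term is at most
\[ 2^{J_a-J_c}\cdot\frac{4R\,2^{J_c}}{n_{a+1}}=\frac{4R}{K\,2^a}. \]
These bounds sum to at most $8R/K$. So at some leaf the expected cost is at least $c+1-8R/K$, as claimed.

For the last statement of the theorem, take $\eta=1$ and the largest $c$ with $\lg^{(c)}N>\max\{6,96R\}$. If $R$ is constant, then $c=\log^*N-O(1)$, and the ratio exceeds $c$.
\end{proof}

\section{Conclusions}

Constant amortized recourse reduces the competitive ratio of online Steiner network from logarithmic to $O(\log^*N)$, for arbitrary requirements. The proof does not analyze how an offline solution changes under arrivals. It needs only that most requests can be handled cheaply online, and that the resulting commitments add little to the offline optimum. For problems with these two properties, Theorems~\ref{thm:gen} and~\ref{thm:lb} determine what recourse can achieve in general.

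The main open question is whether Steiner network has a constant ratio with constant recourse. By Theorem~\ref{thm:lb}, a proof must use more than the existence of a sieve. Presumably it would have to route the deferred requests, which are few and long, over the many short edges of a checkpoint. It would also be interesting to find sieves for prize-collecting and buy-at-bulk network design, and for survivable network design without parallel edges.

\end{document}
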